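\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\title{Sampling Edge Colorings at Vizing's Bound\\ on Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
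\begin{document}
\maketitle

\begin{abstract}
We study uniform sampling of proper $q$-edge colorings of graphs of maximum degree $\Delta$. For every $q\ge\Delta+1$, we prove that heat-bath dynamics on balls of a fixed radius is irreducible and has the optimal relaxation time $O_{\Delta,q}(n)$ on every graph whose girth exceeds a constant depending on $\Delta$ and $q$. This gives a polynomial-time sampler and an FPRAS at Vizing's bound, on these graphs and on random regular graphs. Such mixing results were known on trees, while the best bound for large girth was $q\ge2\Delta$. The proof uses no spatial mixing, which fails in this range. Vizing fans show that local updates dominate Kempe flips of every length. A slowly relaxing function can then be represented by local functions on trees, and positivity of a Bethe quadratic form rules it out.
\end{abstract}

\section{Introduction}
By Vizing's theorem~\cite{Viz64}, a simple graph of maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors, and one can be found in polynomial time. It is not known whether a uniformly random one can be generated efficiently. An edge has up to $2\Delta-2$ neighbors, so with $\Delta+1$ colors it may be impossible to recolor any edge, and a partial coloring need not extend.

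On general graphs, Abdolazimi, Liu, and Oveis Gharan~\cite{ALG21} proved rapid mixing of single-edge Glauber dynamics with $(10/3+o(1))\Delta$ colors. Wang, Zhang, and Zhang~\cite{WZZ24} reduced this to $(2+o(1))\Delta$, and Haqi~\cite{Haq26} to $2\Delta+3$. Mizgerd's proof of Jerrum's conjecture~\cite{Miz26}, applied to the line graph, gives $q\ge2\Delta$. We know of no better earlier bound for graphs of large girth. The large-girth theorems for vertex colorings~\cite{CLMM23,CL26} do not apply, because line graphs contain cliques.

Trees admit far fewer colors. Delcourt, Heinrich, and Perarnau~\cite{DHP20} obtained polynomial mixing for $q\ge\Delta+1$. In the same range, Carlson, Chen, Feng, and Vigoda~\cite{CCFV25} obtained relaxation time $O(n)$ for updates of neighboring edges, and Wang~\cite{Wan26} obtained mixing time $O(n\log n)$. The usual passage from trees to graphs of large girth goes through spatial mixing. That route is closed here: Chen, Wang, Zhang, and Zhang~\cite{CWZZ25} showed that even weak spatial mixing fails on trees when $q<2\Delta-1$. We show that the threshold $\Delta+1$ nevertheless holds at large girth.

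\subsection{Main results}
Let $G=(V,E)$ have $n$ vertices. Let $\Omega$ be the set of its proper $q$-edge colorings and $\pi$ the uniform law on $\Omega$. Write $B_r(x)$ for the ball of radius $r$ about $x$, and $E(U)$ for the set of edges with an endpoint in $U\subseteq V$. The \emph{ball dynamics} of radius $L$ picks a uniform vertex $x$ and resamples the colors of $E(B_L(x))$ uniformly, given all other colors. With $P_x$ denoting the corresponding conditional expectation, put
\[
 \D(f)=\sum_{x\in V}\pi\bigl[(f-P_xf)^2\bigr].
\]

\begin{theorem}\label{thm:main}
Fix $\Delta\ge2$ and $q\ge\Delta+1$. There are constants $L,g,C$, depending only on $\Delta$ and $q$, such that every graph of maximum degree at most $\Delta$ and girth at least $g$ satisfies
\begin{equation}\label{eq:poincare}
 \Var_\pi(f)\le C\,\D(f)\qquad(f:\Omega\to\mathbb R).
\end{equation}
Hence the ball dynamics of radius $L$ is irreducible, its relaxation time is at most $Cn$, and
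\[
 t_{\mathrm{mix}}(\varepsilon)=O_{\Delta,q}\bigl(n^2+n\log(1/\varepsilon)\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:count}
Fix also $m>0$. For graphs of maximum degree at most $\Delta$ with at most $m\log n$ cycles of length less than $g$, there is an FPRAS for $|\Omega|$, and $\pi$ can be sampled within total variation distance $\varepsilon$ in time $\operatorname{poly}(n,\log(1/\varepsilon))$. A random $\Delta$-regular graph belongs to this class with probability tending to one.
\end{corollary}

The order of the relaxation time is optimal, as the indicator of the color of one edge shows. The number of colors is also optimal for this dynamics. If $q=\Delta$ and $G$ is a $\Delta$-regular bipartite graph of large girth, then the exterior of a ball determines its colors from the leaves inward, so every coloring is frozen.

Updates larger than those used on trees are necessary. Color the edge $ij$ of the complete graph on $\mathbb Z_5$ by $i+j$, so that vertex $i$ misses $2i$, and lift this coloring to a cover of large girth. No single edge can change. A change of two edges lying over $ij$ and $ik$ would force $2j=i+k$ and $2k=i+j$, hence $j=k$. Thus neighboring-edge dynamics is reducible for $\Delta=4$ and $q=5$ at every girth.

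\subsection{Proof overview}
Let $A=\sum_x(I-P_x)$. The main step is the inequality $\|Af\|^2\ge c\,\D(f)$. Suppose that it fails along graphs of growing girth. Expanding $\|Af\|^2$ shows that the increments $f-P_xf$ themselves have bounded energy.

The first task is to show that these increments put little weight on frozen regions. A long Kempe chain can be cut at any of its edges, by moves that use only chains ending near the cut. A chain has many edges but at most two ends. This makes the energy of all Kempe flips bounded by $\D$, and it implies that functions of bounded energy rarely see long chains. We can therefore exchange a large ball for an independent coloring of a tree, and repair the exterior along short chains.

After this exchange, $f$ is described near each vertex by a function on a finite tree. Its values lie in a Hilbert space that records the dependence on distant colors. Since the boundary of a ball is comparable to its volume, we cannot add up tree estimates over balls. We subtract the overlaps of adjacent balls instead. The resulting Bethe form is nonnegative on consistent families of local functions, and Cauchy--Schwarz for this form gives a contradiction. Irreducibility is proved afterwards, by cutting one edge at a time.

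The criterion $\|Af\|^2\ge c\,\D(f)$ is the Bochner method~\cite{BCDP06}, used recently in~\cite{GJM26,CL26,Haq26,Miz26}. Counting edges against ends underlies multi-step Vizing chains~\cite{Ber22}, and Mizgerd~\cite{Miz26} also compares long flips with local moves by cutting them. Repair by Kempe flips appears in Efthymiou's sampler~\cite{Eft16}. Preparing an exterior and later undoing the preparation follows~\cite{SZ17,Wan26}. The Bethe form is a quadratic version of Kikuchi's entropy~\cite{Kik51}, and its monotonicity in the radius parallels Bowen's work on the $f$-invariant~\cite{Bow10}. Kempe connectivity for $q$ larger than the chromatic index was proved in~\cite{BDKLN23,Nar23}; we do not use it.

\section{Preliminaries}
All graphs are finite and simple, with maximum degree at most $\Delta$. The letter $C$ denotes constants depending only on $\Delta,q$, and subscripts show further dependence. The radius $L\ge1$ is chosen in Proposition~\ref{prop:compare}. Let $\HH=L^2(\pi)$ and $D_x=I-P_x$, so that $A=\sum_xD_x$ and $\D(f)=\sum_x\|D_xf\|^2=\ip f{Af}$.

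Vertices $x,y$ are \emph{close} if $d(x,y)\le2L+2$. Otherwise the projections $D_x$ and $D_y$ commute. An operator $S$ of norm at most $2$ is \emph{local} if it reads and changes only colors within some distance $t$ of a vertex. It then commutes with all but $C_t$ of the $D_y$, so
\begin{equation}\label{eq:local}
 \D(S\varphi)\le C_t\bigl(\D(\varphi)+\|\varphi\|^2\bigr).
\end{equation}

An $(a,b)$-\emph{chain} of $\sigma$ is a component $K$ of the subgraph formed by the edges colored $a$ or $b$. It is a path or a cycle, and $|K|$ is its number of edges. Exchanging $a$ and $b$ on $K$ is a \emph{flip}, and the result is $\sigma^K$. A flip is \emph{at} $v$ if $v\in K$. For $\alpha=(v,\{a,b\})$, the \emph{end flip} $T_\alpha$, \emph{based} at $v$, flips the $(a,b)$-chain through $v$ if $v$ is one of its ends, and otherwise does nothing. It is an involution of $\Omega$. Put
\[
 \nabla_\alpha\varphi=\varphi-\varphi\circ T_\alpha,\qquad
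 \|\nabla_v\varphi\|^2=\sum_{\alpha\text{ based at }v}\|\nabla_\alpha\varphi\|^2 .
\]

Let $U$ be a connected vertex set whose diameter is small compared with the girth, so that $E(U)$ is a tree. Let $\Omega_U$ be the set of proper colorings of this tree and $\nu$ its uniform law. Write $\sigma_U$ for the restriction of a coloring to $E(U)$. The law $\nu$ can be generated outward from any vertex: given the parent edge, the other edges at a vertex receive a uniform injection of the remaining colors. These laws are therefore consistent under restriction, and a function on $\Omega_U$ may be viewed as a function on any larger tree. Such functions will take values in a Hilbert space, and their norms are taken in $L^2(\nu)$.

Let $M_U$ be conditional expectation under $\nu$ given the colors of $E(U)$, and let $M_\varnothing$ be the mean. The operators $D_y$ and $\nabla_\alpha$ also act on tree colorings. For connected sets $U,U'$ we have:
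\begin{itemize}
\item $M_UM_{U'}=M_{U\cap U'}$ if $U\cap U'\ne\varnothing$, by the Markov property.
\item $M_U$ commutes with $D_y$ if $B_{L+1}(y)\subseteq U$, and $M_UD_y=D_yM_U=0$ if $B_{L+1}(y)\cap U=\varnothing$.
\item $M_U$ commutes with $\nabla_\alpha$ if $\alpha$ is based in $U$, because a path that leaves $U$ does not return.
\end{itemize}

\begin{lemma}\label{lem:tree}
Let $U'\subseteq U$ be connected or empty. Every function $\varphi$ on $\Omega_U$ satisfies
\[
 \|\varphi-M_{U'}\varphi\|^2\le C\sum_{v\in U\setminus U'}\|\nabla_v\varphi\|^2 .
\]
In particular, end flips based in $U$ connect $\Omega_U$.
\end{lemma}
\begin{proof}
Grow $U'$ to $U$ one vertex at a time through connected sets. Suppose that $U_j=U_{j-1}\cup\{v\}$. Given the colors of $E(U_{j-1})$, the new edges at $v$ carry a uniform injection. Some color is always missing at $v$, so recoloring one new edge at a time connects these boundedly many injections. On $\Omega_{U_j}$ each such move is an end flip based at $v$. Hence
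\[
 \|(M_{U_j}-M_{U_{j-1}})\varphi\|^2\le C\|\nabla_vM_{U_j}\varphi\|^2\le C\|\nabla_v\varphi\|^2 .
\]
The increments are orthogonal, and summing them proves the lemma.
\end{proof}

\section{Local recoloring}

\subsection{Color release}
We use Vizing's fan argument with a palette that may be too small.

\begin{lemma}\label{lem:fan}
Suppose that all edges of a graph except $vw$ are properly colored from a palette $\CC$, and that $v$ and $w$ each miss a color of $\CC$. Then one of the following holds.
\begin{enumerate}
\item[(i)] After flipping at most one chain, which has an end adjacent to $v$, the edges at $v$ can be recolored so that all edges are properly colored.
\item[(ii)] Some neighbor $u\ne w$ of $v$ sees every color of $\CC$, and the edges at $v$ can be properly recolored so that $vu$ is the only uncolored edge. Afterwards $v$ and $u$ each miss a color of $\CC$.
\end{enumerate}
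\end{lemma}
\begin{proof}
Put $y_0=w$. Given $y_j$, stop if it misses no color, and otherwise choose a color $d_j$ that it misses. Stop if $d_j$ is missing at $v$ or equals an earlier $d_h$. If not, let $vy_{j+1}$ be the edge colored $d_j$. The vertices $y_j$ are distinct, so the process stops. To \emph{shift up to} $j$ is to give $vy_h$ the color $d_h$ for each $h<j$ and to uncolor $vy_j$.

If $y_j$ misses no color, shifting up to $j$ gives (ii). If $d_j$ is missing at $v$, shift and color $vy_j$ by $d_j$. Finally, suppose that $d_j=d_h=d$ with $h<j$, and let $c$ be missing at $v$. Each of $v,y_h,y_j$ has degree at most one in the $(c,d)$-subgraph, so they do not all lie in one component. Let $j'=h$ if $y_h$ is outside the component of $v$, and $j'=j$ otherwise. Flip the component of $y_{j'}$. The edges at $v$ are unchanged, $y_{j'}$ now misses $c$, and each $y_l$ with $l<j'$ still misses $d_l$. Shift up to $j'$ and color $vy_{j'}$ by $c$.
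\end{proof}

Let $\mathcal T_x$ be the following set of at most $C$ involutions of $\Omega$. It contains the end flips based in $B_2(x)$. For every two colorings of $E(B_1(x))$, it also contains the \emph{exchange} that replaces either one by the other when the result is proper, and otherwise does nothing. Two colorings are \emph{linked at $x$} if a word in $\mathcal T_x$, of length bounded by an absolute constant, takes one to the other.

\begin{lemma}\label{lem:link}
If $G$ is triangle-free and $K$ is a chain of $\sigma$ through $x$, then $\sigma$ and $\sigma^K$ are linked at $x$.
\end{lemma}
\begin{proof}
We may assume that $K$ has no end in $B_2(x)$. Let $K$ have colors $a,b$, let $xy\in K$ have color $a$, and put $\CC=[q]\setminus\{a,b\}$. Both $x$ and $y$ see $a$ and $b$, so each misses a color of $\CC$.

Call $\tau\in\Omega$ a \emph{release} of $xy$ if it differs from $\sigma$ only on $E(B_1(x))$, agrees with $\sigma$ on $K-xy$, and has $K-xy$ as a union of $(a,b)$-chains. There are at most two such chains, and they end at $x$ or $y$. Flipping them gives a coloring that differs from $\sigma^K$ only on $E(B_1(x))$. A release therefore links $\sigma$ and $\sigma^K$.

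Apply Lemma~\ref{lem:fan}, with $v=x$, to the edges colored from $\CC$ together with the uncolored edge $xy$. In case (i), make the flip in both $\sigma$ and $\sigma^K$. The recoloring at $x$ is then a release.

In case (ii), the vertex $u$ misses $a$ or $b$, so $u\notin K$. Let $K'$ be the $(a,b)$-chain ending at $u$, possibly empty. After flipping $K'$ in both $\sigma$ and $\sigma^K$ if necessary, we may assume that $u$ misses $a$. Make the recoloring in (ii) and color $xu$ by $a$, obtaining $\sigma_1\in\Omega$. In $\sigma_1$, the edges of $(K-xy)\cup\{xu\}\cup K'$ form one or two $(a,b)$-chains. Let $\widetilde K$ be the one containing $xu$. The other, if present, ends at $y$. Flipping these chains gives a coloring that differs from $(\sigma^K)^{K'}$ only at the edges of $x$. It thus suffices to link $\sigma_1$ and $\sigma_1^{\widetilde K}$, and we may assume that $\widetilde K$ has no end in $B_2(x)$.

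Apply Lemma~\ref{lem:fan} again in $\sigma_1$, with palette $\CC$, uncolored edge $ux$, and $v=u$. Case (i) releases $xu$ from $\widetilde K$ and finishes the proof as before. Case (ii) gives a neighbor $z\ne x$ of $u$ that misses $a$ or $b$. Since $G$ is triangle-free, $z\ne y$. Moreover $z$ lies on neither $K$ nor $\widetilde K$, because it would be an end in $B_2(x)$. Flipping the $(a,b)$-chain at $z$ in $\sigma$, $\sigma^K$ and $\sigma_1$ if necessary, we may assume that $z$ misses $a$. Make the recoloring in (ii) and color $uz$ by $a$. The result is proper, differs from $\sigma$ only at the edges of $x$ and $u$, and gives both $xy$ and $xu$ colors from $\CC$. It is a release of $xy$ from $K$.
\end{proof}

\subsection{Long chains}
For $f:\Omega\to\mathbb R$ define
\[
 \K(f)=\E_{\sigma\sim\pi}\sum_K|K|\bigl(f(\sigma)-f(\sigma^K)\bigr)^2,
\]
where the sum is over all chains of $\sigma$. Note that $\sum_v\|\nabla_vf\|^2\le2\K(f)$.

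\begin{proposition}\label{prop:compare}
There is $L=L(\Delta,q)$ such that $\K(f)\le C\,\D(f)$ on every triangle-free graph.
\end{proposition}
\begin{proof}
The elements of $\mathcal T_x$ preserve $\pi$. By Lemma~\ref{lem:link}, telescoping along each of the boundedly many possible words gives
\[
 \E\sum_{K\ni x}\bigl(f(\sigma)-f(\sigma^K)\bigr)^2\le C\sum_{T\in\mathcal T_x}\|f-f\circ T\|^2 .
\]
An exchange fixes $P_xf$, so its term is at most $4\|D_xf\|^2$. Sum over $x$. A chain is counted at least $|K|$ times on the left. It has at most two ends, so it is counted at most $C$ times on the right. Thus
\[
 \K(f)\le C_1\,\E\sum_K\bigl(f(\sigma)-f(\sigma^K)\bigr)^2+C_1\D(f),
\]
with $C_1$ independent of $L$. Take $L=\lceil2C_1\rceil$. Chains with $|K|>L$ contribute at most $\K(f)/2$ to the right side. Flipping the $(a,b)$-chain through $x$ when it has at most $L$ edges is an involution that fixes $P_xf$. The remaining chains therefore contribute at most $C\D(f)$.
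\end{proof}

We fix this $L$ from now on. Apply the proposition to $\varphi\one\{\sigma(e)=a\}$ for an edge $e$ at $v$. This function vanishes after a chain through $e$ is flipped from a state with $\sigma(e)=a$. Using \eqref{eq:local} and summing over $e$ and $a$, we obtain
\begin{equation}\label{eq:hardy}
 \bigl\|\varphi\,\one\{\text{some chain through $v$ has more than $\ell$ edges}\}\bigr\|^2
 \le\frac C\ell\bigl(\D(\varphi)+\|\varphi\|^2\bigr).
\end{equation}

The later arguments concern a sequence of graphs $G_i$ of girth at least $10i$. We suppress the index $i$ and write $\Lim$ for the limit in $i$ along a fixed nonprincipal ultrafilter. Radii are held fixed while this limit is taken. A \emph{family} $\varphi=(\varphi_x)$ is a finite list of functions for each $G_i$, each attached to a center $x\in V$. Centers may repeat. Put
\[
 \tn\varphi^2=\Lim\sum_x\|\varphi_x\|^2 .
\]
A family in $\HH$ is \emph{regular} if $\sum_x(\|\varphi_x\|^2+\D(\varphi_x))$ is bounded in $i$. It is \emph{tight} if it is a limit of regular families in $\tn\cdot$. Both properties survive moving the centers and repeating members boundedly often. By \eqref{eq:local}, local operators of bounded range preserve regularity.

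Let $\Bad_x(s,\ell)$ be the set of colorings from which some sequence of at most $s$ flips, all at vertices of $B_s(x)$, uses a chain with more than $\ell$ edges.

\begin{lemma}\label{lem:bad}
If $\varphi$ is tight and $s$ is fixed, then $\tn{\varphi_x\one_{\Bad_x(s,\ell)}}\to0$ as $\ell\to\infty$.
\end{lemma}
\begin{proof}
We may assume that $\varphi$ is regular. There are boundedly many sequences of vertices and color pairs, so fix one for each center and induct on its length. By \eqref{eq:hardy}, the event that the first chain has more than $\ell_1$ edges has squared mass $O(1/\ell_1)$. Off this event the first flip agrees with its truncation $T$ at length $\ell_1$, which is a local involution. The family $\varphi\circ T$ is regular, so the induction hypothesis applies to it and the remaining flips. Let $\ell\to\infty$ and then $\ell_1\to\infty$.
\end{proof}

\subsection{Path lifting}
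Fix $R$ and $x$, and put $\Lambda=B_R(x)$. Choose $s_R\ge R+2$ so that $s_R\ge9(|\Omega_\Lambda|+1)$ for every possible $\Lambda$. Call $\sigma\in\Omega$ \emph{good} if $\sigma\notin\Bad_x(s_R,i)$. For large $i$, any $s_R$ flips near $x$ that start from a good coloring take place inside a tree.

For good $\sigma$ and $\xi\in\Omega_\Lambda$, define $\iota(\xi,\sigma)\in\Omega$ as follows. Put $\xi$ on $E(\Lambda)$. For each boundary edge $uw$, where $u\in\Lambda$ and $w\notin\Lambda$, exchange the colors $\sigma(uw)$ and $\xi(uw)$ along the part of their chain that lies beyond $w$. These parts lie in disjoint subtrees, so the result is proper. We have $\iota(\sigma_\Lambda,\sigma)=\sigma$, and $\sigma$ can be recovered from $\iota(\xi,\sigma)$ and $\sigma_\Lambda$.

\begin{lemma}\label{lem:lift}
Let $\sigma$ be good, let $\tau=\iota(\xi,\sigma)$, and let $\alpha$ be based in $\Lambda$. If $T_\alpha$ changes no boundary edge of $\xi$, then $\iota(T_\alpha\xi,\sigma)=T_\alpha\tau$. If it changes $uw$, then $\iota(T_\alpha\xi,\sigma)$ is obtained from $T_\alpha\tau$ by at most eight end flips based in $B_1(u)$. Every $\iota(\xi,\sigma)$ is reached from $\sigma$ by at most $s_R$ flips at vertices of $B_{R+1}(x)$.
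\end{lemma}
\begin{proof}
We first argue as if $G$ were a tree. The first assertion is immediate. For the second, let $T_\alpha$ change $uw$ from $a$ to $b$, and let $c=\sigma(uw)$. The chain starts in $\Lambda$, so no other boundary edge changes. Beyond $w$, the coloring $T_\alpha\tau$ arises from $\sigma$ by the successive exchanges $c\to a\to b$, whereas the target arises by $c\to b$. These agree if $c\in\{a,b\}$. Otherwise we must perform $b\to a\to c\to b$ beyond $w$, with no net change on the side of $u$.

Prepare that side as follows. Make $u$ miss $a$ by at most one end flip based at $u$. If $u$ now has an edge $uz$ colored $c$, make $z$ miss $a$ by at most one end flip based at $z$. The first flip avoids $uw$, and the second stays beyond $z$. Next flip the $(b,a)$-, $(a,c)$- and $(c,b)$-chains through $uw$, in this order. Each ends at $u$ or $z$, and on the side of $u$ the only change is that $uz$ goes from $c$ to $a$. Both $u$ and $z$ now miss $c$, so one more end flip restores $uz$. Finally, undo the preparation.

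By Lemma~\ref{lem:tree}, fewer than $|\Omega_\Lambda|$ end flips join $\sigma_\Lambda$ to $\xi$. Lift them in order, and then lift $T_\alpha$. Each flip that occurs is among the first $s_R$ in a sequence starting at the good coloring $\sigma$. Its chain thus has at most $i$ edges, which justifies the tree computation and proves the last assertion.
\end{proof}

Define $J_x=J_x^R:\HH\to L^2(\Omega_\Lambda;\HH)$ by
\[
 (J_x\varphi)(\xi)(\sigma)=\varphi\bigl(\iota(\xi,\sigma)\bigr)\,\one\{\sigma\text{ is good}\}.
\]
The operators $M_U$, $D_y$ and $\nabla_\alpha$ act on $J_x\varphi$ through $\xi$. The map $J_x$ commutes with resampling any set of edges that have both endpoints in $\Lambda$. In particular, it commutes with $D_y$ when $B_{L+1}(y)\subseteq\Lambda$.

The map $(\xi,\sigma)\mapsto(\sigma_\Lambda,\iota(\xi,\sigma))$ is injective on good pairs. By Lemma~\ref{lem:lift}, its image contains every $(\xi',\tau)$ with $\tau\notin\Bad_x(2s_R,i)$, the preimage being $(\tau_\Lambda,\iota(\xi',\tau))$. Therefore
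\begin{equation}\label{eq:isometry}
 \ip{J_x\varphi}{J_x\psi}=\pi(h\varphi\psi),\qquad
 0\le h\le1,\qquad h=1\text{ off }\Bad_x(2s_R,i).
\end{equation}
In particular, $J_x$ is a contraction. Reversing the flips in Lemma~\ref{lem:lift} also gives
\begin{equation}\label{eq:badJ}
 \bigl\|\one\{\sigma\in\Bad_x(s,\ell)\}J_x\varphi\bigr\|\le\bigl\|\one_{\Bad_x(s+s_R,\ell)}\varphi\bigr\|.
\end{equation}

Say that $\alpha$ \emph{exits at} $uw$ if the chain flipped by $T_\alpha$ first leaves $\Lambda$ through $uw$. Put $\Gamma_u(\varphi)=\sum_{\beta,\gamma}((\nabla_\beta\varphi)\circ\gamma)^2$, where $\beta$ ranges over end flips based in $B_1(u)$ and $\gamma$ over words of at most seven such flips. On good pairs, the law of $T_\alpha\iota(\xi,\sigma)$ is dominated by $\pi$. Telescoping along the word in Lemma~\ref{lem:lift} gives
\begin{equation}\label{eq:transfer}
 \|\nabla_\alpha J_x\varphi-J_x\nabla_\alpha\varphi\|^2
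 \le C\sum_{uw}\pi\bigl[\one\{\alpha\text{ exits at }uw\}\,\Gamma_u(\varphi)\bigr].
\end{equation}
In a given coloring, at most $2q$ end flips exit at $uw$. Summing over $\alpha$ shows that for $j\le R-1$,
\begin{equation}\label{eq:shell}
 \sum_{v:\,j\le d(v,x)\le R}\|\nabla_vJ_x\varphi\|^2\le C\sum_{v:\,j\le d(v,x)\le R+1}\|\nabla_v\varphi\|^2 .
\end{equation}

\section{Spectral estimates}

\subsection{Localization}
For a regular family, Proposition~\ref{prop:compare} shows that the numbers
\begin{equation}\label{eq:tj}
 t_j(\varphi)=\Lim\sum_x\sum_{v:\,d(v,x)=j}\|\nabla_v\varphi_x\|^2
 \qquad\text{satisfy}\qquad\sum_jt_j(\varphi)<\infty .
\end{equation}
The function $\varphi_x$ may still depend on colors whose distance from $x$ grows with $i$. That dependence is carried by the variable $\sigma$ in $J_x\varphi_x$.

\begin{lemma}\label{lem:localize}
Let $\varphi,\psi$ be tight families.
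\begin{enumerate}
\item[(a)] For each $R$, $\Lim\sum_x|\ip{J_x\varphi_x}{J_x\psi_x}-\ip{\varphi_x}{\psi_x}|=0$.
\item[(b)] $\sup_{R\ge k+2}\tn{(I-M_{B_k(x)})J_x\varphi_x}\to0$ as $k\to\infty$.
\item[(c)] If $y=y(x)$ lies within a fixed distance $t$ of $x$, then $\tn{J_x\varphi_x-J_y\varphi_x}\to0$ as $R\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $J_x$ is a contraction, we may assume that the families are regular. Part (a) follows from \eqref{eq:isometry} and Lemma~\ref{lem:bad}. By Lemma~\ref{lem:tree} and \eqref{eq:shell}, the square of the norm in (b) is at most $C\sum_{j>k}t_j(\varphi)$.

For (c), fix $R$ and $\ell$ and put $R'=R+t+\ell+1$. Let $P$ be the operator that resamples $E(B_{R'}(x))\setminus E(B_{R-t}(x))$. Suppose that $\sigma\notin\Bad_x(s_R+t,\ell)$. For large $i$ it is good for both centers, and the two colorings $\iota(\xi,\sigma)$, formed at $x$ and at $y$ from the same tree coloring, differ only on the resampled edges. Hence $J_xP\varphi_x=J_yP\varphi_x$ on this event. By \eqref{eq:badJ} and Lemma~\ref{lem:bad},
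\[
 \tn{J_x\varphi_x-J_y\varphi_x}\le2\,\tn{(I-P)\varphi_x}+\delta(R,\ell),
\]
where $\delta(R,\ell)\to0$ as $\ell\to\infty$. Let $J'=J_x^{R'+2}$, which commutes with $P$. The family $(I-P)\varphi_x$ is regular, and $P$ fixes the functions on $\Omega_{B_{R-t}(x)}$. So (a) gives
\[
 \tn{(I-P)\varphi_x}=\tn{(I-P)J'\varphi_x}\le\tn{(I-M_{B_{R-t}(x)})J'\varphi_x}.
\]
By (b), this tends to zero as $R\to\infty$, uniformly in $\ell$.
\end{proof}

\subsection{The Bethe form}
For an edge $e=uv$ and $j\ge1$, put $B_j(e)=B_j(u)\cap B_j(v)$. Let $M_{B_0(e)}$ be conditional expectation given the color of $e$. Suppose that each vertex $v$ carries a mean-zero $\HH$-valued function $\Phi^v$ on $\Omega_{B_k(v)}$. For $0\le j\le k$ define the quadratic form
\[
 S_j(\Phi)=\sum_v\Bigl(\|M_{B_j(v)}\Phi^v\|^2-\frac12\sum_{e\ni v}\|M_{B_j(e)}\Phi^v\|^2\Bigr),
\]
and write $S_j(\Phi,\Psi)$ for its polarization. The inconsistency of $\Phi$ is measured by
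\[
 \eta(\Phi)^2=\sum_{uv\in E}\|M_{B_k(uv)}(\Phi^u-\Phi^v)\|^2 .
\]

\begin{lemma}\label{lem:bethe}
We have $S_0(\Phi)\ge0$, and for $j<k$,
\[
 S_{j+1}(\Phi)\ge S_j(\Phi)-C\,\eta(\Phi)\Bigl(\sum_v\|\Phi^v\|^2\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix $v$ and put $h_e=M_{B_0(e)}\Phi^v$ for $e\ni v$. The colors of two edges at $v$ form a uniform distinct pair. Viewing the $h_e$ as mean-zero functions on $[q]$, we get
\[
 \Bigl\|\sum_eh_e(\xi_e)\Bigr\|^2
 =\sum_e\|h_e\|^2-\frac1{q-1}\sum_{e\ne e'}\ip{h_e}{h_{e'}}_{[q]}
 \le\frac q{q-1}\sum_e\|h_e\|^2 .
\]
Since $\sum_e\|h_e\|^2=\ip{M_{\{v\}}\Phi^v}{\sum_eh_e(\xi_e)}$, it follows that $\sum_e\|h_e\|^2\le2\|M_{\{v\}}\Phi^v\|^2$. Thus $S_0\ge0$.

Suppose first that $\eta=0$, and write $[U]$ for the common value of $\|M_U\Phi^v\|^2$. Rearranging gives
\begin{align*}
 S_{j+1}-S_j={}&\sum_{e=uv}\Bigl([B_{j+1}(e)]-[B_j(u)]-[B_j(v)]+[B_j(e)]\Bigr)\\
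 &+\sum_v\Bigl([B_{j+1}(v)]-[B_j(v)]-\sum_{e\ni v}\bigl([B_{j+1}(e)]-[B_j(v)]\bigr)\Bigr).
\end{align*}
We have $B_{j+1}(e)=B_j(u)\cup B_j(v)$, and the colorings of these two balls are independent given that of $B_j(e)$. Likewise, the colorings of the sets $B_{j+1}(e)$, $e\ni v$, are independent given that of $B_j(v)$. Each bracket is therefore nonnegative by Bessel's inequality. For general $\eta$, evaluate each bracket with a single function $\Phi^v$. Only sets $U\subseteq B_k(uv)$ require a change from $\Phi^u$ to $\Phi^v$, and Cauchy--Schwarz bounds the total error as stated.
\end{proof}

We also need a rooted form of $S_j$. Root a large tree ball at $x$, and let $p(v)$ be the parent of $v$. For $j\ge L+1$ put
\[
 \Pi_v=M_{B_j(v)}-M_{B_j(v\,p(v))},\qquad
 H_j=M_{B_j(x)}+\sum_{0<d(v,x)\le j+L+1}\Pi_v .
\]
If $b=D_xb$, then conditioning on a set that misses $B_{L+1}(x)$ annihilates $b$. Hence
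\begin{equation}\label{eq:rooted}
 \sum_v\ip{M_{B_j(v)}b}\psi-\sum_e\ip{M_{B_j(e)}b}\psi=\ip b{H_j\psi},
\end{equation}
where the sums are over the sets that meet $B_{L+1}(x)$.

Let $W_v$ be the tree ball with the descendants of $v$ at distance at least $j$ from $v$ removed. Then $W_v\cap B_j(v)=B_j(v\,p(v))$, so $M_{W_v}\Pi_v=0$. The set $W_v$ contains $B_j(x)$, and it contains $B_j(v')$ whenever $v'\ne v$ and $d(v',x)\le d(v,x)$. Thus $M_{B_j(x)}$ and the $\Pi_v$ are projections with mutually orthogonal ranges. Since $M_{W_v}$ commutes with $D_x$, the vectors $D_x\Pi_v\psi$ are mutually orthogonal as well. In particular,
\begin{equation}\label{eq:orth}
 \sum_v\|\Pi_v\psi\|^2\le\|(I-M_{B_j(x)})\psi\|^2,\qquad
 \Bigl\|\sum_vD_x\Pi_v\psi\Bigr\|^2=\sum_v\|D_x\Pi_v\psi\|^2 .
\end{equation}

\subsection{A Bochner inequality}
\begin{proposition}\label{prop:bochner}
There are $g_0,c>0$, depending only on $\Delta,q$, such that $\|Af\|^2\ge c\,\D(f)$ for all $f$ on every graph of girth at least $g_0$.
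\end{proposition}
\begin{proof}
Otherwise there are graphs $G_i$ of girth at least $10i$ and functions $f$ with $\D(f)=1$ and $\|Af\|\to0$.

\smallskip\noindent\emph{Step 1: the increments of $f$ are tight.}
Put $a_x=D_xf$. Commutation gives
\begin{equation}\label{eq:expand}
 \|Af\|^2=\sum_{x,y\text{ close}}\ip{a_x}{a_y}+\sum_{x,y\text{ not close}}\|D_ya_x\|^2 .
\end{equation}
The first sum is bounded, so the second is too, and $(a_x)$ is regular.

Let $\nabla^\ell_\alpha$ be defined like $\nabla_\alpha$, but flipping only chains with at most $\ell$ edges. It commutes with all but $C_\ell$ of the $D_y$, so Proposition~\ref{prop:compare} gives
\[
 \sum_\alpha\D(\nabla_\alpha^\ell f)\le C_\ell\sum_\alpha\|\nabla_\alpha f\|^2+\sum_y\sum_\alpha\|\nabla_\alpha a_y\|^2=O_\ell(1).
\]
Also $\sum_\alpha\|\nabla_\alpha f-\nabla_\alpha^\ell f\|^2\le2\K(f)/\ell\le C/\ell$. Hence $(\nabla_\alpha f)$ is tight.

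\smallskip\noindent\emph{Step 2: local representatives.}
Fix $r\ge3L+4$ and $k\ge2r+L+3$, and let $R$ be large. Below, $o(1)$ denotes a quantity whose $\Lim$ tends to zero as $R\to\infty$, with $r,k$ fixed. We write $X\approx Y$ for families with $\tn{X-Y}\to0$ as $R\to\infty$. Finally, $\epsilon_r$ and $\epsilon_k$ depend only on their subscript and tend to zero as it grows. Define
\[
 F^x=(M_{B_k(x)}-M_\varnothing)J_xf,\qquad b_x=D_xF^x=M_{B_k(x)}J_xa_x .
\]
We claim that, for $\alpha$ based in $B_k(x)$,
\begin{equation}\label{eq:gradF}
 \nabla_\alpha F^x\approx M_{B_k(x)}J_x\nabla_\alpha f .
\end{equation}
Indeed, sum \eqref{eq:transfer} over the pairs $(x,\alpha)$. If $\alpha$ exits $B_R(x)$ at $uw$, its chain has at least $R-k$ edges. For a given coloring and a given $u$, this happens for at most $C_k$ triples $(x,\alpha,w)$. After a change of variables by the word $\gamma$ in $\Gamma_u$, the sum is at most
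\[
 C_k\sum_v\ \sum_{\beta\text{ based at }v}\bigl\|\nabla_\beta f\cdot\one_{\Bad_v(8,R-k-1)}\bigr\|^2 .
\]
This is $o(1)$ by Lemma~\ref{lem:bad}, which proves \eqref{eq:gradF}.

Combining \eqref{eq:gradF} with Lemma~\ref{lem:tree} for $U'=\varnothing$ gives
\begin{equation}\label{eq:sizeF}
 \sum_x\|F^x\|^2\le C_k+o(1),\qquad
 S_r(F)\le\sum_x\|M_{B_r(x)}F^x\|^2\le C_r+o(1),
\end{equation}
where $C_r\ge1$ does not depend on $k$. Now let $U\subseteq B_k(x)\cap B_k(y)$ be connected. By \eqref{eq:gradF} and Lemma~\ref{lem:localize}(c), $\nabla_\alpha M_U(F^x-F^y)\approx0$ for $\alpha$ based in $U$. Lemma~\ref{lem:tree} then gives
\begin{equation}\label{eq:consistent}
 M_UF^x\approx M_UF^y,\qquad\text{and in particular}\qquad\eta(F)=o(1).
\end{equation}
Put $b^v=\sum_xM_{B_k(v)}b_x$, the sum being over those $x$ for which $B_{L+1}(x)$ meets $B_k(v)$. The collection $b=(b^v)$ has $\eta(b)=0$ and $\sum_v\|b^v\|^2\le C_k$.

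\smallskip\noindent\emph{Step 3: $S_r(b)\le\epsilon_k+o(1)$.}
Since $b_x$ is a function on $\Omega_{B_k(x)}$, we have $H_kb_x=b_x$. Lemma~\ref{lem:bethe} and \eqref{eq:rooted} therefore give
\[
 S_r(b)\le S_k(b)=\sum_{d(x,y)\le k+L+1}\ip{b_x}{b_y}.
\]
By Lemma~\ref{lem:localize}(b),(c), in the sum over close pairs we may replace $b_x$ and $b_y$ by $J_xa_x$ and $J_xa_y$, at cost $\epsilon_k+o(1)$. By part (a), we may then replace them by $a_x$ and $a_y$. For the other pairs,
\[
 \ip{b_x}{b_y}=\ip{D_yb_x}{D_xb_y}\le\tfrac12\|D_yb_x\|^2+\tfrac12\|D_xb_y\|^2 .
\]
If $d(x,y)\le k-L-1$, then $D_yb_x=M_{B_k(x)}J_xD_ya_x$, which has norm at most $\|D_ya_x\|$.

Suppose that $k-L\le d(x,y)\le k+L+1$. Root the tree at $x$, and let $w$ be the ancestor of $y$ at distance $L+1$. Let $U$ be $B_k(x)$ with the subtree of $w$ removed. Then $U$ misses $B_{L+1}(y)$, so by Lemma~\ref{lem:tree},
\[
 \|D_yb_x\|^2\le\|(I-M_U)b_x\|^2\le C\sum_{v\in B_k(x)\setminus U}\|\nabla_vJ_xa_x\|^2 .
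\]
Each such $v$ satisfies $d(v,x)\ge k-2L-1$ and $d(v,y)\le3L+2$. By \eqref{eq:shell} and \eqref{eq:tj}, these pairs contribute at most $\epsilon_k+o(1)$ in total. Comparison with \eqref{eq:expand} gives $S_r(b)\le\|Af\|^2+\epsilon_k+o(1)$, and $\|Af\|\to0$.

\smallskip\noindent\emph{Step 4: $S_r(b,F)\ge1-\epsilon_r-\epsilon_k-o(1)$.}
Expand each $b^v$ into its terms $b_x$. In the terms containing $b_x$, replace every $F^v$ by $F^x$, using \eqref{eq:consistent}. By \eqref{eq:rooted},
\[
 S_r(b,F)=\sum_x\ip{b_x}{D_xH_rF^x}+o(1).
\]
By Lemma~\ref{lem:localize}(a),(b), we have $1-\epsilon_k-o(1)\le\sum_x\|b_x\|^2\le1$. It therefore suffices to show that $\sum_x\|D_xH_rF^x-b_x\|^2\le\epsilon_r+o(1)$. We have
\[
 D_xH_rF^x-b_x=-(I-M_{B_r(x)})b_x+\sum_vD_x\Pi_vF^x .
\]
If $d(v,x)\le r-L-1$, then $D_x$ commutes with $\Pi_v$, so $D_x\Pi_vF^x=\Pi_vb_x$.

Suppose that $r-L\le d(v,x)\le r+L+1$. Let $w$ be the ancestor of $v$ at distance $L+2$ from $x$, and let $U$ be the part of $B_r(v)$ in the subtree of $w$. Then $U$ misses $B_{L+1}(x)$. Every $z\in B_r(v)\setminus U$ lies in $B_{3L+4}(x)$ and in $B_r(v\,p(v))$, so end flips based at $z$ commute with $\Pi_v$. By Lemma~\ref{lem:tree},
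\[
 \|D_x\Pi_vF^x\|^2\le\|(I-M_U)\Pi_vF^x\|^2\le C\sum_\alpha\|\Pi_v\nabla_\alpha F^x\|^2,
\]
where $\alpha$ ranges over the end flips based in $B_{3L+4}(x)$. Summing over $v$ with \eqref{eq:orth} gives
\[
 \|D_xH_rF^x-b_x\|^2\le C\|(I-M_{B_r(x)})b_x\|^2+C\sum_\alpha\|(I-M_{B_r(x)})\nabla_\alpha F^x\|^2 .
\]
Now use \eqref{eq:gradF}, and apply Lemma~\ref{lem:localize}(b) to the tight families $(a_x)$ and $(\nabla_\alpha f)$. The sum over $x$ is at most $\epsilon_r+o(1)$, with $\epsilon_r$ independent of $k$.

\smallskip\noindent\emph{Step 5: conclusion.}
Fix $r$ with $\epsilon_r\le1/4$, and put $t=1/(2C_r)$. Lemma~\ref{lem:bethe} and \eqref{eq:consistent} show that $S_r(b-tF)\ge-o(1)$. For large $k$, Steps 3 and 4 and \eqref{eq:sizeF} give
\[
 S_r(b-tF)=S_r(b)-2tS_r(b,F)+t^2S_r(F)\le\epsilon_k-t+C_rt^2+o(1)=\epsilon_k-\frac1{4C_r}+o(1).
\]
Taking $k$ and then $R$ large gives a contradiction.
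\end{proof}

\section{Mixing bounds}
By Proposition~\ref{prop:bochner}, every nonzero eigenvalue of $A$ is at least $c$. It remains to identify the kernel. To \emph{cut} an edge $uv$ is to replace it by two pendant edges $uu'$ and $vv'$. This does not decrease the girth, and it preserves the degree bound. If $G'$ is the cut graph, we regard $\Omega$ as the subset of $\Omega'=\Omega(G')$ on which the two pendant edges agree. Cutting every edge of $G$ leaves a disjoint union of stars.

\begin{lemma}\label{lem:irreducible}
The ball dynamics is irreducible on every graph of sufficiently large girth.
\end{lemma}
\begin{proof}
Suppose not. The dynamics is irreducible on a union of stars. By cutting edges one at a time, we find graphs $G_i$ of girth at least $10i$ on which it is reducible, but for which cutting one edge $uv$ gives a graph $G_i'$ on which it is irreducible. On $G_i'$, Proposition~\ref{prop:bochner} gives $\D\ge c\Var$.

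Fix a large $\ell$. For $\sigma'\in\Omega'$, let $a$ and $b$ be the colors of $uu'$ and $vv'$. If $a\ne b$, let $K$ be the $(a,b)$-chain containing $uu'$, and otherwise let $K$ be empty. Call $\sigma'$ \emph{short} if $|K|\le\ell$. Then $K$ avoids $vv'$, and flipping it gives a coloring $\rho(\sigma')\in\Omega$. The map $\rho$ is onto and at most $q$-to-one.

Since there are at least two communicating classes in $\Omega$, one of them, $X$, has a preimage $X'=\rho^{-1}(X)$ of measure at most $1/2$. Let $\sigma'$ be uniform on $X'$, and let $\sigma'_y$ be obtained by resampling the ball about $y$ in $G'$. The inequality $\D\ge c\Var$ for $\one_{X'}$ says that
\begin{equation}\label{eq:escape}
 \sum_y\PP(\sigma'_y\notin X')\ge c/2 .
\end{equation}
If $y$ is farther than $\ell+L+2$ from both $u$ and $v$, then $\rho(\sigma'_y)$ differs from $\rho(\sigma')$ by an update at $y$, so its term vanishes. Only $C_\ell$ terms remain.

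Take $R=\ell+2L+6$ and $\Lambda=B_R(u)$ in $G$. We have $\D(\one_X)=0$, so $X$ is closed under flips by Proposition~\ref{prop:compare}. The single function $\one_X/\|\one_X\|$ is a regular family. By Lemma~\ref{lem:bad}, the fraction of $X$ that is not good for $\Lambda$ has $\Lim$ zero. By Lemma~\ref{lem:lift}, $\iota(\xi,\sigma)\in X$ for every good $\sigma\in X$ and every $\xi$. This has two consequences.

First, suppose that $\sigma'_y$ is short and $\rho(\sigma')$ is good. The colorings $\rho(\sigma'_y)$ and $\rho(\sigma')$ differ only on edges with both endpoints in $\Lambda$. So $\rho(\sigma'_y)$ has the form $\iota(\xi,\rho(\sigma'))$ and lies in $X$. In the limit, only the events that $\sigma'_y$ is not short contribute to \eqref{eq:escape}.

Second, $\sigma\mapsto\iota(\xi,\sigma)$ injects the good elements of $X$ with any given restriction to $E(\Lambda)$ into the elements of $X$ with restriction $\xi$. The restriction of a uniform element of $X$ is therefore asymptotically uniform on $\Omega_\Lambda$. Let $\nu'$ be the uniform law on colorings of the two trees obtained by cutting $E(\Lambda)$ at $uv$. There are $q|\Omega_\Lambda|$ such colorings. Since $|X'|\ge|X|$, the restriction of $\sigma'$ has density at most $q$ with respect to $\nu'$ in the limit.

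Under $\nu'$, the chain $K$ continues through each vertex with probability at most $\theta=(\Delta-1)/(q-1)<1$. A coloring thus fails to be short with probability at most $\theta^\ell$. An update can make such a coloring short only if it contains $vv'$ or one of the first $\ell+1$ edges of $K$, and there are at most $C\ell$ such updates. By reversibility under $\nu'$, the limit of the sum in \eqref{eq:escape} is at most $C\ell\theta^\ell$. This is less than $c/2$ for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:bochner} and Lemma~\ref{lem:irreducible} give \eqref{eq:poincare}. The transition operator is $I-A/n$. It is an average of projections, so its spectrum is nonnegative and its relaxation time is at most $Cn$. Since $|\Omega|\le q^{\Delta n/2}$, the bound $t_{\mathrm{mix}}(\varepsilon)\le\lceil Cn\log(|\Omega|/\varepsilon)\rceil$ completes the proof.
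\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Let $G'$ be obtained from any graph $G$ by cutting an edge $vw$. Given a coloring of $G'$, delete the two pendant edges and apply Lemma~\ref{lem:fan} to $vw$ with the palette $[q]$. Case (ii) cannot occur, so we obtain a coloring of $G$. The original coloring is determined by this one, the old colors at $v$, the colors of the pendant edges, and the end and colors of the flipped chain. Hence
\begin{equation}\label{eq:ratio}
 \kappa\le|\Omega(G)|/|\Omega(G')|\le1,\qquad\kappa=\kappa(\Delta,q)>0 .
\end{equation}
The same lemma finds an initial coloring in polynomial time.

Cut one edge from each cycle of length less than $g$, obtaining $G_0$. Theorem~\ref{thm:main} provides a sampler for $G_0$, and by \eqref{eq:ratio} a uniform coloring of $G_0$ lies in $\Omega(G)$ with probability at least $\kappa^{m\log n}=n^{-O(1)}$. Rejection sampling therefore gives a sampler for $G$, and it also estimates $|\Omega(G)|/|\Omega(G_0)|$. Now cut the remaining edges one at a time. Every graph in this sequence has girth at least $g$, and each successive ratio is a probability of at least $\kappa$ that can be estimated by sampling. The last graph is a union of stars, whose colorings are counted exactly. The standard product estimator~\cite{JVV86} gives the FPRAS. Finally, a random $\Delta$-regular graph has a bounded expected number of cycles of length less than $g$~\cite{Bol80}.
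\end{proof}

The girth and the constant in Theorem~\ref{thm:main} come from a compactness argument, and we obtain no explicit bound on them. The proof also gives only a Poincar\'e inequality, so $O(n\log n)$ mixing, which holds on trees~\cite{Wan26}, remains open at large girth. Sampling with $\Delta+1$ colors on all simple graphs remains open as well. Proposition~\ref{prop:compare} already holds for every triangle-free graph. Large girth is needed only to lift paths and to identify the local law with that of a tree.

\end{document}
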